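\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newcommand{\E}{{\mathbf E}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\pf}[1]{\medskip\noindent{\em #1.}\ }
\newcommand{\eop}{\hfill$\Box$\medskip}

\title{On the least cover time of planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jonasson and Schramm showed that a connected planar graph with $n$ vertices and degrees at most $M$ has cover time at least $c(M)n(\log n)^2$. We prove that the asymptotically best constant is $\tan(\pi/M)/(2\pi)$ for $M=3,4,6$, and is $(1+o(1))/M$ when $M\to\infty$ with $M=o(\log n)$. For all $n$ and all $M\ge3$, the least cover time has order $n\log n+n(\log n)^2/M$. This disproves a conjecture of Jonasson and Schramm. It also settles a conjecture of Dembo, Peres, Rosen and Zeitouni, which is false as stated but true for graphs of average degree $M-o(1)$. The lower bound comes from uniformizing a surface glued from inscribed polygons.
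\end{abstract}

\section{Introduction}

Throughout, $G=(V,E)$ is a finite connected simple graph with $n\ge2$ vertices. Run a simple random walk on $G$ from a vertex $v$, and let $C$ be the first time by which it has seen every vertex. The expectation $\E_vC$ is the {\em cover time} from $v$. Feige \cite{F} showed that $\E_vC\ge(1-o(1))n\log n$ for all $G$ and $v$. For planar $G$ with degrees at most $M$, Jonasson and Schramm \cite{JS} proved that
\[
c(M)\,n(\log n)^2<\E_vC<6n^2 .
\]

Two conjectures have been made about the best $c(M)$. Jonasson and Schramm proposed that one can take $c(M)=c/\log(M+2)$. Dembo, Peres, Rosen and Zeitouni \cite[Section 9]{DPRZ} proposed that for $M=3,4,6$ the asymptotically best constant is
\begin{equation}\label{eDPRZ}
\frac{M}{4\pi}\tan\frac{\pi}{M},
\end{equation}
the value for the honeycomb, square and triangular lattices. Simulations by Mendon\c{c}a \cite{Me} cast doubt on (\ref{eDPRZ}) for the honeycomb. Matsumoto and Takai \cite{MT} obtained a bound $cn(\log n)^2/(M(g+1))$, with an unspecified $c$, for sequences of graphs of genus $g$ whose circle packings satisfy additional convergence assumptions.

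For $M\ge3$ put
\[
\gamma_M:=\max\Bigl\{\frac{\tan(\pi/M)}{2\pi},\ \frac1{(\sqrt M+\sqrt3)^2}\Bigr\}.
\]
Then $1/(2M)\le\gamma_M\le1/M$ and $M\gamma_M\to1$. For $M\le6$ the first term is the larger.

\begin{theorem}\label{tLower}
There is an absolute constant $A$ such that, for every $M\ge3$, every planar graph $G$ with degrees at most $M$ and every $v\in V$,
\[
\E_vC\ge\gamma_M\,|E|\,(\log n)^2\bigl(1-A(\log n)^{-1/8}\bigr).
\]
\end{theorem}

The second theorem shows that this bound is sharp. Let $\tau(n,M)$ be the minimum of $\E_vC$ over all $n$-vertex planar graphs with degrees at most $M$ and all starting vertices.

\begin{theorem}\label{tSharp}
\begin{enumerate}
\item[\rm(i)] If $M\in\{3,4,6\}$ and $n\to\infty$, then
\[
\tau(n,M)\sim\frac{\tan(\pi/M)}{2\pi}\,n(\log n)^2 .
\]
\item[\rm(ii)] If $M\to\infty$ and $M=o(\log n)$, then $\tau(n,M)\sim n(\log n)^2/M$.
\item[\rm(iii)] For all $n\ge2$ and $M\ge3$, $\tau(n,M)$ is within an absolute constant factor of $n\log n+n(\log n)^2/M$.
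\end{enumerate}
\end{theorem}

The upper bounds in Theorem~\ref{tSharp} hold from every starting vertex, so the theorem is also true for $\max_v\E_vC$. Part (iii) refutes the conjecture of \cite{JS}. Part (i) shows that (\ref{eDPRZ}) is too large by the factor $M/2$. The reason is that short paths hanging from a lattice bring the average degree down to $2$ while hardly changing the resistances. On the other hand, if the average degree is $M-o(1)$, and in particular if $G$ is $M$-regular, then Theorem~\ref{tLower} gives the lower bound (\ref{eDPRZ}). For $M=3,4,6$ this value is attained by graphs of average degree $M-o(1)$; see the first remark in Section~\ref{sSharp}.

As in \cite{JS}, we attach disjoint disks to the vertices and estimate resistances with logarithmic test functions. To avoid losing a constant factor, we replace the circle packing by a surface glued from polygons, in the spirit of Bowers and Stephenson \cite{BS}, and use the following theorem of Koebe \cite[Chapter III]{AS}.

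\begin{theorem}\label{tKoebe}
A Riemann surface homeomorphic to a domain in the plane is conformally equivalent to a domain in $\C$.
\end{theorem}

We pass from resistances to cover times through the Gaussian free field, following Ding, Lee and Peres \cite{DLP}, Lupu \cite{L} and Zhai \cite{Z}.

The exact constant for a fixed $M=5$ or $M\ge7$ remains open. For $M=5$ we show that it lies between $\gamma_5=0.1156\ldots$ and $3/(8\pi)=0.1193\ldots$. We do not improve the upper bound $6n^2$.

\section{Preliminaries}

In this section and the next, all implied constants are absolute. Write $d_x$ for the degree of $x$, $\pi_x:=d_x/(2|E|)$, and $H(u,v)$ for the expected time to hit $v$ from $u$. The {\em effective resistance} is
\[
R(u,v):=\sup_f\frac{(f(u)-f(v))^2}{{\cal D}(f)},\qquad
{\cal D}(f):=\sum_{\{x,y\}\in E}(f(x)-f(y))^2 .
\]
It is also the least energy $\sum_e\theta(e)^2$ of a unit flow $\theta$ from $u$ to $v$. It is a metric on $V$, and $\diam W$ denotes the diameter of $W\subset V$ in this metric. We use the identity $H(u,v)+H(v,u)=2|E|R(u,v)$ (see \cite{AF}) and Tetali's formula \cite{T}
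\[
H(v,w)=|E|\sum_x\pi_x\bigl(R(v,w)+R(w,x)-R(v,x)\bigr).
\]
Averaging the latter over $w$ gives, for every $v$,
\begin{equation}\label{eAvg}
\E_vC\ge\sum_w\pi_wH(v,w)=|E|\sum_{w,x}\pi_w\pi_xR(w,x).
\end{equation}

The {\em Gaussian free field} rooted at $w$ is the centered Gaussian process $(\eta_x)_{x\in V}$ with $\eta_w=0$ and $\E(\eta_x-\eta_y)^2=R(x,y)$. Put $\mu(W):=\E\max_{x\in W}\eta_x$, which does not depend on the root. The Sudakov--Fernique inequality \cite[Theorem 2.2.3]{AT} says that, of two centered Gaussian processes on a finite set, one whose increments all have variance at least as large has expected maximum at least as large. The maximum of $b$ independent standard Gaussians has mean between $\sqrt{2\log b}-O(1)$ and $\sqrt{2\log b}$. Hence
\begin{equation}\label{eSud}
\mu(V)\le\sqrt{\diam V\cdot\log n},\qquad
\mu(Z)\ge\sqrt r\,\bigl(\sqrt{\log|Z|}-O(1)\bigr)
\end{equation}
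whenever distinct vertices of $Z$ are at resistance at least $r$.

Now let the walk have independent exponential holding times of mean $1$, which leaves expected hitting and cover times unchanged. The {\em local time} at $x$ is the time spent at $x$ divided by $d_x$. Part (a) of the next theorem is due to Lupu \cite{L} and Zhai \cite[Theorem 3.1]{Z}, and part (b) is contained in \cite[Theorem 1.1]{Z}.

\begin{theorem}\label{tZhai}
Start the walk at $w$, and root $\eta$ at $w$.
\begin{enumerate}
\item[\rm(a)] Let ${\cal L}_x(t)$ be the local time at $x$ at the moment when the local time at $w$ reaches $t>0$. Then $\bigl(\sqrt{2{\cal L}_x(t)}\bigr)_{x\in V}$ is stochastically dominated by $\bigl(\max\{\eta_x+\sqrt{2t},0\}\bigr)_{x\in V}$.
\item[\rm(b)] There are absolute constants $A_0,c_0>0$ such that, with $r=\diam V$ and for all $\lambda\ge A_0$,
\[
\PP_w\Bigl(C\ge|E|\bigl(\mu(V)^2+\sqrt{\lambda r}\,\mu(V)+\lambda r\bigr)\Bigr)\le A_0e^{-c_0\lambda}.
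\]
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lCover}
For every $v\in V$ and every nonempty $W\subset V$,
\[
\mu(W)^2-2\diam W\le\frac{\E_vC}{|E|}\le\diam V\cdot\bigl(\sqrt{\log n}+O(1)\bigr)^2 .
\]
\end{lemma}

\pf{Proof} For the upper bound, integrate Theorem~\ref{tZhai}(b) and use (\ref{eSud}).

For the lower bound, by the strong Markov property it suffices to bound the mean of the time $C_W$ needed to visit all of $W$, starting from some $w\in W$. Let ${\cal L}$ be the local time at $w$ at time $C_W$. By Theorem~\ref{tZhai}(a) and the symmetry of $\eta$,
\[
\PP_w({\cal L}\ge t)\ge\PP_w\bigl({\cal L}_x(t)=0\text{ for some }x\in W\bigr)\ge\PP\bigl(\max_W\eta\ge\sqrt{2t}\bigr).
\]
As $\max_W\eta\ge0$, integration and Jensen's inequality give $\E_w{\cal L}\ge\mu(W)^2/2$. Let $T$ be the first time, not before $C_W$, at which the walk is at $w$. The expected time spent at $w$ before $T$ is $\pi_w\E_wT$ by \cite[Proposition 2.3]{AF}. Thus $\E_wT=2|E|\,\E_w{\cal L}\ge|E|\mu(W)^2$. Finally, $\E_w(T-C_W)\le\max_{x\in W}H(x,w)\le2|E|\diam W$.
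\eop

\section{Proof of Theorem~\ref{tLower}}

Let $G$ be planar with degrees at most $M$, and write $\gamma=\gamma_M$ and $\ell=\log n$. By increasing $A$ we may assume that $n$ is large. Planarity enters mainly through the following lemma.

\begin{lemma}\label{lRes}
There are pairwise disjoint open disks $B(z_v,r_v)\subset\C$, $v\in V$, such that for all $u\ne v$,
\[
\sqrt{R(u,v)/\gamma}\ge\sqrt{L(u,v)}-O(1),\qquad\text{where }L(u,v):=\log\frac{|z_u-z_v|^2}{r_ur_v}.
\]
\end{lemma}

From it we shall deduce a bound for the free field.

\begin{lemma}\label{lMax}
If $\emptyset\ne W\subset V$ and $\diam W\le2\gamma\ell^{5/4}$, then
\[
\mu(W)\ge\sqrt\gamma\,\bigl(\log|W|-O(\ell^{7/8})\bigr).
\]
\end{lemma}

\pf{Proof of Theorem~\ref{tLower} from Lemma~\ref{lMax}}
Put $t:=\E_vC/|E|$. We may assume that $t\le\gamma\ell^2$. Since $\E_vC\ge n-1\ge|E|/3$ and $\gamma\le1/M$, this forces $M\le3\ell^2$.

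By (\ref{eAvg}) there is a vertex $x$ with $\sum_w\pi_wR(w,x)\le t$. The set $W_0:=\{w:R(w,x)\le2t\}$ then has $\pi(W_0)\ge1/2$, so $|W_0|\ge(n-1)/M$. Since $\diam W_0\le4t$, Lemma~\ref{lCover} gives
\[
\mu(W_0)^2\le9t\le9\gamma\ell^2 .
\]
Let $r:=\gamma\ell^{5/4}$, and let $Z$ be a maximal subset of $W_0$ with pairwise resistances at least $r$. By (\ref{eSud}), $\log|Z|=O(\ell^{3/4})$. The balls of radius $r$ about the points of $Z$ cover $W_0$. One of them is therefore a set $W$ with $\diam W\le2r$ and $\log|W|\ge\ell-O(\ell^{3/4})$. Lemmas \ref{lCover} and \ref{lMax} now give
\[
t\ge\gamma\bigl(\ell-O(\ell^{7/8})\bigr)^2-4r=\gamma\ell^2\bigl(1-O(\ell^{-1/8})\bigr),
\]
as required.
\eop

\pf{Proof of Lemma~\ref{lMax} from Lemma~\ref{lRes}}
We compare $\eta$ with a branching random walk, as is customary for the free field on $\Z^2$ (see \cite{BZ}).

By Lemma~\ref{lRes}, $L(u,v)\le3\ell^{5/4}$ for distinct $u,v\in W$. Disjointness of the disks gives $|\log(r_u/r_v)|\le L(u,v)$. After dividing the size of $W$ by at most $O(\ell^{5/4})$ and rescaling the plane, we may therefore assume that $r_v\in[1/2,1]$ for all $v\in W$. Then
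\begin{equation}\label{eSep}
0\le2\log|z_u-z_v|\le L(u,v)\le3\ell^{5/4}\qquad(u\ne v\text{ in }W).
\end{equation}

Let $q:=\lceil\exp(\ell^{3/4})\rceil$, and call the half-open cells of the grid $q^j\Z^2$ the {\em $j$-squares}. Choose $J=O(\ell^{1/2})$ so that $q^J$ exceeds all the distances in (\ref{eSep}). For $j=1,\dots,J$ in turn, sort the $j$-squares into four classes by the parities of their coordinates, and keep only the centers in the most populous class. We are left with $U\subset W$ such that $\log|U|\ge\log|W|-O(\ell^{1/2})$, and such that remaining centers in different $j$-squares are at distance at least $q^j$. In particular, they all lie in one $J$-square.

Give each square $Q$ an independent centered Gaussian variable $\xi_Q$ of variance $\log q$. For $v\in U$ let $Q_j(v)$ be the $j$-square containing $z_v$, and put $Y_v:=\sum_{j=1}^{J-1}\xi_{Q_j(v)}$. If $j\ge1$ is the largest index with $Q_j(u)\ne Q_j(v)$, then
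\[
\E(Y_u-Y_v)^2=2j\log q\le L(u,v).
\]
If there is no such index, then $Y_u=Y_v$. Lemma~\ref{lRes} and the Sudakov--Fernique inequality therefore give
\begin{equation}\label{eSF}
\mu(W)\ge\sqrt\gamma\,\bigl(1-O(\ell^{-3/8})\bigr)\,\E\max_{v\in U}Y_v .
\end{equation}

For a $j$-square $Q$ containing $k\ge1$ of the remaining centers, let $g(Q)$ be the expected maximum of $\sum_{i=1}^{j-1}\xi_{Q_i(v)}$ over these centers. We claim that
\begin{equation}\label{eInd}
g(Q)\ge\log k-\log(4q^2)-(j-1)\,O(\ell^{3/8}).
\end{equation}
For $j=1$ this holds because $g(Q)=0$ and, by (\ref{eSep}), $k\le4q^2$. For $j>1$, let $k_1\ge k_2\ge\cdots$ be the numbers of centers in the occupied $(j-1)$-squares inside $Q$. Since $\sum_{b\le n}1/b\le2\ell$, some $b\le q^2$ satisfies $bk_b\ge k/(2\ell)$. Among the first $b$ of these squares, select the one with the largest $\xi$. This value has mean at least
\[
\sqrt{\log q}\,\bigl(\sqrt{2\log b}-O(1)\bigr)\ge\log b-O(\ell^{3/8}),
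\]
because $\log b\le2\log q$. The selection is independent of the variables of smaller squares, and the selected square contains at least $k/(2\ell b)$ centers. So (\ref{eInd}) follows by induction.

With $j=J$ we obtain $\E\max_UY\ge\log|U|-O(\ell^{7/8})$, and (\ref{eSF}) finishes the proof.
\eop

The constant $\gamma$ in Lemma~\ref{lRes} comes from an inequality for polygons. Part (a) below combines the edge-average interpolation of Crouzeix and Raviart \cite{CR} with a discrete Wirtinger inequality, for which see Izmestiev \cite{I}. We give a direct proof.

\begin{lemma}\label{lPoly}
Let $P$ be a convex polygon inscribed in the unit circle, whose sides $s_j$ subtend angles $\alpha_j\in(0,2\pi/3]$ at the origin. Let $h$ belong to the Sobolev space $H^1(P)$, and let $h_j$ be its mean on $s_j$. Put $t_j:=\tan(\alpha_j/2)$ and $\bar h:=\sum t_jh_j/\sum t_j$. Then:
\begin{enumerate}
\item[\rm(a)] $\sum_j2t_j(h_j-\bar h)^2\le\int_P|\nabla h|^2$.
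\item[\rm(b)] If $h$ equals a constant $h_0$ on $B(0,1/20)$, then $(\bar h-h_0)^2\le O(1)\int_P|\nabla h|^2$.
\end{enumerate}
\end{lemma}

\pf{Proof} (a) Let $T_j$ be the triangle with base $s_j$ and apex $0$. Its area is $\sin(\alpha_j/2)\cos(\alpha_j/2)$. Let $a_j,a_{j+1}$ be the means of $h$ on its two radial sides, and put $m_j:=(a_j+a_{j+1})/2$ and $\delta_j:=a_{j+1}-a_j$. By adding a constant to $h$, assume that $\sum t_jm_j=0$.

By the divergence theorem, the mean of $\nabla h$ over $T_j$ has component $2(h_j-m_j)/\cos(\alpha_j/2)$ normal to $s_j$ and component $\delta_j/\sin(\alpha_j/2)$ along $s_j$. Hence
\begin{equation}\label{eTri}
\int_{T_j}|\nabla h|^2\ge4t_j(h_j-m_j)^2+\frac{\delta_j^2}{t_j}\ge2t_jh_j^2+\Bigl(\frac{\delta_j^2}{t_j}-4t_jm_j^2\Bigr).
\end{equation}
Define a continuous function $\psi$ on the unit circle as follows. On the arc over $s_j$, at signed angular distance $x$ from its midpoint, put
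\[
\psi:=m_j\frac{\cos x}{\cos(\alpha_j/2)}+\frac{\delta_j}2\,\frac{\sin x}{\sin(\alpha_j/2)} .
\]
Over this arc, $\int\psi=2t_jm_j$ and $2\int(\psi'^2-\psi^2)=\delta_j^2/t_j-4t_jm_j^2$. Thus $\psi$ has mean zero, and by Wirtinger's inequality the bracketed terms in (\ref{eTri}) have a nonnegative sum. Since $\sum t_jh_j^2\ge\sum t_j(h_j-\bar h)^2$, part (a) follows.

(b) Integrating along rays from $s_j/20$ to $s_j$ gives
\[
|h_j-h_0|\le\frac{10}{\area T_j}\int_{T_j}|\nabla h| .
\]
As $\area T_j\ge t_j/4$ and $\sum t_j\ge\pi$, we get $|\bar h-h_0|\le(40/\pi)\int_P|\nabla h|$. Now apply the Cauchy--Schwarz inequality.
\eop

\pf{Proof of Lemma~\ref{lRes}}
We first assign an angle $\alpha_{x,e}\in(0,2\pi/3]$ to each vertex $x$ and each edge $e$ at $x$, so that $\sum_e\alpha_{x,e}\le2\pi$ for every $x$, and
\begin{equation}\label{eAngle}
\frac12\cot\frac{\alpha_{x,e}}2+\frac12\cot\frac{\alpha_{y,e}}2\le\frac1{2\pi\gamma}\qquad\text{for every }e=\{x,y\}.
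\end{equation}
If $\gamma=\tan(\pi/M)/(2\pi)$, take all angles equal to $2\pi/M$. Otherwise, orient the edges so that all outdegrees are at most $3$. This is possible by Hall's theorem, since any $k$ vertices span at most $3k$ edges. Give the tail and the head of each edge the angles
\[
\alpha:=\frac{2\pi}{\sqrt3\,(\sqrt M+\sqrt3)},\qquad\beta:=\frac{2\pi}{\sqrt M\,(\sqrt M+\sqrt3)},
\]
respectively. Then $3\alpha+M\beta=2\pi$, and the left side of (\ref{eAngle}) is at most $1/\alpha+1/\beta=1/(2\pi\gamma)$.

Fix a drawing of $G$ in the plane. For each $x$, let $P_x$ be a polygon inscribed in the unit circle with one side of angle $\alpha_{x,e}$ for each edge $e$ at $x$, in the cyclic order of the drawing. If these angles sum to less than $2\pi$, add further sides of angle at most $2\pi/3$. Note that $P_x\supset B(0,1/2)$.

For each edge $e=\{x,y\}$, glue the corresponding open sides of $P_x$ and $P_y$ by the orientation-preserving similarity that places the two polygons on opposite sides of their common side. The open polygons and the glued open sides form a Riemann surface, whose transition maps are similarities. It is homeomorphic to a thin neighborhood of the drawing of $G$. By Theorem~\ref{tKoebe}, it has an injective conformal map $\phi$ into $\C$.

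Let $\phi_x$ be the restriction of $\phi$ to the interior of $P_x$, and put
\[
z_x:=\phi_x(0),\qquad r_x:=|\phi_x'(0)|/8 .
\]
We apply Koebe's estimates \cite[Chapter 2]{D} on $B(0,1/2)$. The one-quarter theorem shows that the image of $\phi_x$ contains $B(z_x,r_x)$, so these disks are disjoint. The growth theorem gives $|\phi_x(z)-z_x|\le|\phi_x'(0)|\,|z|/(1-2|z|)^2$, so $\phi_x$ maps $B(0,1/20)$ into $B(z_x,r_x/2)$.

Fix $u\ne v$, and put $d:=|z_u-z_v|$, $a:=\log(r_u/d)$ and $b:=\log(d/r_v)$. Then $b-a=L:=L(u,v)$. Let $h$ be the function $\log|(z-z_u)/(z-z_v)|$ truncated to the interval $[a,b]$. It equals $a$ on $B(z_u,r_u/2)$ and $b$ on $B(z_v,r_v/2)$. By conformal invariance,
\[
\sum_x\int_{P_x}|\nabla(h\circ\phi_x)|^2\le\int_\C|\nabla h|^2=2\pi L .
\]
Let $f(x)$ be the weighted mean of Lemma~\ref{lPoly} for the function $h\circ\phi_x$ on $P_x$. Part (b) of that lemma gives $f(v)-f(u)\ge L-O(\sqrt L)$.

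For $e=\{x,y\}$, the gluing is affine, so the mean $h_e$ of $h\circ\phi$ on the glued side is the same in $P_x$ as in $P_y$. By the Cauchy--Schwarz inequality and (\ref{eAngle}),
\[
2\pi\gamma\,(f(x)-f(y))^2\le2\tan\frac{\alpha_{x,e}}2\,(h_e-f(x))^2+2\tan\frac{\alpha_{y,e}}2\,(h_e-f(y))^2 .
\]
Summing over $e$ and using Lemma~\ref{lPoly}(a), we find that ${\cal D}(f)\le L/\gamma$. Inserting $f$ in the definition of $R(u,v)$ proves the lemma.
\eop

\section{Proof of Theorem~\ref{tSharp}}\label{sSharp}

All three lower bounds follow from Theorem~\ref{tLower} and $|E|\ge n-1$, together with Feige's bound in the case of (iii). It remains to construct examples. Put $m:=\lfloor M/3\rfloor$, so that $m\ge M/5$. To {\em link} two vertices is to join them by $m$ new paths of length $2$. A link has resistance $2/m$.

We begin with (iii). Replace each edge of the infinite rooted binary tree by a link. (Gurel-Gurevich and Nachmias \cite{GN} used similar trees to obtain transience.) List the root first and then, for each tree edge in breadth-first order, its $m$ midpoints followed by its new endpoint. The first $n$ vertices span a connected planar graph with degrees at most $3m\le M$ and at most $2n$ edges. Each of them is within resistance $1+(2/m)\log_2n$ of the root. Lemma~\ref{lCover} now gives (iii).

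The examples for (i) and (ii) are dual to tilings. A {\em tiling} is a locally finite family of segments in the plane, called {\em sides}, that meet only at endpoints and is invariant under a lattice $\Lambda$ of translations. The components of the complement are the {\em tiles}, and each side must separate two different tiles. Each side $s$ is declared either {\em fast}, with weight $w_s=1$, or {\em slow}, with weight $w_s=2$, in a $\Lambda$-invariant way. Regarding sides as vectors, let the {\em resistivity} $\rho$ be the least number such that
\begin{equation}\label{eRho}
\sum_{s\bmod\Lambda}w_s\langle s,y\rangle^2\le\rho\,\area(\C/\Lambda)\,|y|^2\qquad\text{for all vectors }y .
\end{equation}
For $K\ge1$, we speak of an {\em $(M,K)$-tiling} if the following hold.
\begin{enumerate}
\item[(T1)] Each tile has at most $M$ sides, and two tiles share at most one fast side.
\item[(T2)] We have $\rho\le K$ and $\area(\C/\Lambda)\ge1/K$. The tiles and some fundamental parallelogram of $\Lambda$ have diameter at most $K$.
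\item[(T3)] For each point $p$ of a tile, the squares of the angles subtended at $p$ by the sides within distance $1$ of $p$ have sum at most $K$.
\end{enumerate}
Any single tiling with bounded tiles satisfies (T2) and (T3) for some $K$. These conditions serve to make the estimates uniform in $M$.

\begin{lemma}\label{lTile}
Consider an $(M,K)$-tiling with $k$ sides per period, $k'$ of them slow. For all large $N$ there is a connected simple planar graph $G_N$ with degrees at most $M$, with $O(kN^2)$ edges, with at least $ck'N^2$ vertices of degree $2$, and with resistance diameter at most
\[
\frac\rho\pi\log N+O(1).
\]
The threshold for $N$, the constant $c>0$ and the implied constants depend only on $K$.
\end{lemma}

\pf{Proof of (i) and (ii) from Lemma~\ref{lTile}}
Suppose that $M=o(\log n)$, and that for some fixed $K$ we have $(M,K)$-tilings with $k\le\sqrt n$ and $k'\ge k/K$. Put $\lambda:=\sqrt{(\log n)/M}$, which tends to infinity, and $N:=\sqrt{n/(k\lambda)}$. Then $G_N$ has $O(n/\lambda)$ edges and at least a constant times $n/\lambda$ vertices of degree $2$. Attach a path of length $O(\lambda)$ to each of these vertices, so that the total number of vertices is exactly $n$. The resulting graph has $(1+o(1))n$ edges and resistance diameter at most $(\rho/2\pi)\log n+O(\lambda)$. As $\lambda=o((\log n)/M)$, Lemma~\ref{lCover} gives
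\begin{equation}\label{eUp}
\tau(n,M)\le(1+o(1))\Bigl(\frac\rho{2\pi}+o\Bigl(\frac1M\Bigr)\Bigr)n(\log n)^2 .
\end{equation}

For (i), take the tiling by regular $M$-gons of side $1$, with all sides fast. By rotational symmetry the quadratic form in (\ref{eRho}) equals $\frac12\sum|s|^2\,|y|^2$. There are $M/2$ sides per tile, and a tile has area $(M/4)\cot(\pi/M)$. Hence $\rho=\tan(\pi/M)$. Now pass to a sparse sublattice of $\Lambda$ and make one side per period slow. This raises $\rho$ by an arbitrarily small amount, and (i) follows from (\ref{eUp}).

For (ii) we fill most of the plane with disks, as in the assemblages of Hashin and Shtrikman \cite{HS}. Fix $\varepsilon>0$; until the end of this proof, constants may depend on $\varepsilon$. Choose finitely many disjoint closed disks in the open unit square, of radii $r_i$ and total area at least $1-\varepsilon$. Let $M$ be large, and inscribe a regular $M$-gon $P_i$ in the $i$th disk. Call the concentric copy of $P_i$ scaled by $1-1/M$ a {\em hub}. Draw the boundaries of the $P_i$ and of the hubs, the segments joining their corresponding corners, and the parts of the square grid of mesh $1/M$ that lie outside the $P_i$. Repeat the picture with period $\Z^2$.

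The corners and junctions cut this drawing into {\em segments} of length at most $4/M$. Each hub is surrounded by $M$ trapezoids, and each tile other than a hub is bounded by at most $K_0=O(1)$ segments, where we take $K_0\ge4$. Call a closed grid square {\em full} if it misses all the $P_i$. Define the sides as follows.
\begin{itemize}
\item Each side of a hub is a fast side.
\item A segment between two full squares is cut into $\lfloor M/4\rfloor$ equal slow sides.
\item Every other segment is cut into $\lfloor M/K_0\rfloor$ equal slow sides.
\end{itemize}
Then (T1) holds, $k=O(M^3)$ and $k'\ge k/2$.

We bound $\rho$ by treating the three kinds of sides separately. By symmetry, the hubs contribute at most
\[
\sum_i\frac M2\Bigl(\frac{2\pi r_i}M\Bigr)^2\le\frac{2\pi}M .
\]
There are at most $2(\varepsilon+o(1))M^2$ segments of the second kind per period, each contributing at most $2M^{-2}/\lfloor M/4\rfloor$. There are $O(M)$ segments of the third kind, each contributing $O(M^{-3})$. Therefore
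\[
\rho\le\bigl(2\pi+16\varepsilon+o(1)\bigr)/M ,
\]
and (T2) holds with a bounded $K$.

To check (T3), note that for $1/M\le t\le2$ a disk of radius $t$ meets $O(t^2M^2)$ segments, of which $O(tM)$ are sides of hubs. The $O(1)$ segments within distance $1/M$ of $p$ contribute at most $\pi^2$ each. A segment at distance $t\ge1/M$ contributes $O(t^{-2}M^{-2})$ if it is a side of a hub, and $O(t^{-2}M^{-3})$ otherwise. Summing over dyadic $t$ gives $O(1+(\log M)/M)=O(1)$.

So (\ref{eUp}) applies, and letting $\varepsilon\to0$ proves (ii).
\eop

\noindent{\bf Remarks.}
1. For the regular tiling with no slow sides, the graph $G_N$ constructed below has order $N^2$ vertices, all but $O(N)$ of them of degree $M$. By Lemma~\ref{lCover} and Theorem~\ref{tLower}, its cover time is asymptotic to (\ref{eDPRZ}) times $n(\log n)^2$.

2. At the center of each square of the grid $\Z^2$, draw a bar of length $1/2$, horizontal or vertical according to the checkerboard color. Join each end of the bar to the two nearest corners of its square. The bars and joins form a tiling by convex pentagons, with fourfold symmetry and $\sum|s|^2=3/2$ per unit area. Thus $\rho=3/4$, and the argument for (i) gives $\tau(n,5)\le(3/(8\pi)+o(1))n(\log n)^2$.

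\pf{Proof of Lemma~\ref{lTile}}
Let $D:=B(0,N)$. Translate the tiling so that $\partial D$ avoids the endpoints of the sides and is tangent to no side. Let $\Gamma$ be the graph on the Riemann sphere whose edges are the nonempty sets $s\cap\overline D$ and their reflections in $\partial D$. The circle itself is not drawn. Call the components of the complement of $\Gamma$ {\em regions}. A {\em seam region} is one whose closure meets $\partial D$, and a {\em seam edge} is one that borders a seam region. Folding the sphere along $\partial D$ maps each region into a single tile. Hence each edge separates two different regions, and a seam region has at most $2M$ edges. Every other region is a tile or a reflected tile.

To obtain $G_N$, start with the planar dual of $\Gamma$, and subdivide once every edge that is dual to a slow side or to a seam edge. Then split the vertex of each seam region into a chain of vertices. Each chain vertex receives a block of $m$ cyclically consecutive edges, except that the last may receive fewer, and consecutive chain vertices are linked. A chain has at most $\lceil2M/m\rceil\le10$ vertices, and the first of them represents the region.

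The graph $G_N$ is connected and planar. By (T1) it is simple and has degrees at most $M$. The counts of edges and of vertices of degree $2$ follow from (T2). Every vertex is within $20$ steps of a vertex representing a region, so it suffices to bound the resistance between the representatives of two distinct regions.

Choose points $p,p'\notin\{0,\infty\}$ in these two regions, and put
\[
\omega:=\frac1{2\pi}\,d\arg\frac{z-p}{z-p'},\qquad\theta(e):=\int_e\omega
\]
for oriented edges $e$ of $\Gamma$. By the argument principle, $\theta$ is a unit flow between the two regions in the dual of $\Gamma$. It extends to $G_N$ by sending the required amount through each link. For the chain of a region $X$, this amount is at most $\sum_{e\subset\partial X}|\theta(e)|$. The links of that chain therefore have energy at most
\[
10\cdot\frac2m\cdot2M\sum_{e\subset\partial X}\theta(e)^2=O(1)\sum_{e\subset\partial X}\theta(e)^2 .
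\]
Consequently, with $w_e$ the weight of the side from which $e$ comes, the resistance is at most
\begin{equation}\label{eEnergy}
\sum_ew_e\theta(e)^2+O(1)\sum_{e\text{ seam}}\theta(e)^2 .
\end{equation}

We first estimate the contribution of the edges in $\overline D$. Let $d(z)$ be the distance from $z$ to $\{p,p'\}$. Viewed as a vector field, $\omega$ satisfies $|\omega|\le1/d$ and $|\nabla\omega|=O(d^{-2})$. By (T2), the sum of $w_s|s|^2$ over the sides meeting a disk of bounded radius is $O(1)$. Group the sides according to the period parallelogram $F$ that contains their midpoint, and let $d(F):=\inf_Fd$. There are three cases.

\medskip\noindent{\bf Case 1:} edges within distance $10K$ of $p$ or $p'$. Here $|\theta(e)|$ is at most the sum of the angles that $e$ subtends at $p$ and at $p'$. A side at distance at least $1$ from a point subtends an angle at most $|s|$ there. So (T3) shows that these edges contribute $O(1)$ to (\ref{eEnergy}).

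\medskip\noindent{\bf Case 2:} other edges within distance $10K$ of $\partial D$. This includes all the remaining seam edges. Each $F$ contributes $O(d(F)^{-2})$, and only $O(2^i)$ of the parallelograms concerned have $d(F)\le2^i$. The total is again $O(1)$.

\medskip\noindent{\bf Case 3:} all other edges. These are whole sides, and their parallelograms lie in $D\cap\{d\ge1\}$. For a side $s$ belonging to $F$ and any $z\in F$,
\[
\theta(s)=\langle s,\omega(z)\rangle+O\bigl(|s|\,d(F)^{-2}\bigr).
\]
Apply (\ref{eRho}) and average over $z\in F$. This shows that $F$ contributes at most $\rho\int_F|\omega|^2+O(d(F)^{-3})$. The errors sum to $O(1)$.

\medskip
Altogether, the edges in $\overline D$ contribute at most $\rho\int_{D\cap\{d\ge1\}}|\omega|^2+O(1)$. Let $\chi(z,z')$ be the chordal distance between $z/N$ and $z'/N$. For an absolute constant $c_1>0$, the domain of integration lies in
\[
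\Omega:=\{z:\chi(z,p)\ge c_1/N,\ \chi(z,p')\ge c_1/N\}.
\]
Reflection in $\partial D$ preserves $\chi$ and the integral of $|\omega|^2$, and it carries $\omega$, up to sign, to the form defined by the reflected points. So the same bound holds for the edges outside $D$, with an integral over $\Omega\setminus D$. Hence (\ref{eEnergy}) is at most $\rho\int_\Omega|\omega|^2+O(1)$.

Finally, $|z-p|/|z-p'|$ is a constant multiple of $\chi(z,p)/\chi(z,p')$. The map $z\mapsto(z-p)/(z-p')$ therefore sends $\Omega$ into an annulus about $0$ whose radii have ratio $O(N^2)$. It follows that $\int_\Omega|\omega|^2\le\pi^{-1}\log N+O(1)$, which proves the lemma.
\eop

\end{document}
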